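\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage{fullpage}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\cpt}{\mathbb K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sh}{\mathsf S}
\newcommand{\K}{\mathrm K}
\newcommand{\Ktop}{\mathrm K^{\mathrm{top}}}
\newcommand{\Kinf}{\mathrm K^{\mathrm{inf}}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\HN}{\mathrm{HN}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
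\newcommand{\fib}{\operatorname{fib}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\map}{\rightarrow}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmquote}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Algebraic $\K$-theory of $C^*$-algebras with traces]{The Jiang--Su algebra, cyclic homology, and the algebraic $\K$-theory of $C^*$-algebras with traces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19D50, 19D55, 46L80; 46L10, 46L35}
\keywords{algebraic $\K$-theory, Jiang--Su algebra, Karoubi conjecture, cyclic homology, regulators, ultrapowers}

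\begin{abstract}
Algebraic and topological $\K$-theory agree for stable and for $\cO_\infty$-stable $C^*$-algebras. We prove a comparison theorem for the Jiang--Su algebra $\cZ$, which allows for traces. If every separable subalgebra of $A$ commutes with a unital copy of $\cZ$, then the two theories differ in positive degrees exactly by the cyclic homology of $A$ over $\QQ$. We compute this cyclic homology when $A$ is nuclear or an ultraproduct of nuclear $\cZ$-stable algebras. All higher algebraic $\K$-groups of such an algebra are thereby expressed through its Elliott invariant. For the ultrapower of the hyperfinite $\mathrm{II}_1$ factor they are $\RR$ in odd degrees and $0$ in even degrees. For every unital nuclear $C^*$-algebra $A$ we determine the kernel of $\K_n(A)\map\K_n(A\otimes\cZ)$ for all $n\geqslant 1$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

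\begin{center}
{\bf Introduction}
\end{center}

The algebraic $\K$-theory of a $C^*$-algebra is hard to compute, already for $\CC$. It becomes accessible after a suitable stabilization. Suslin--Wodzicki \cite{SW}, building on work of Higson \cite{Hig}, proved Karoubi's conjecture that it agrees with topological $\K$-theory for stable $C^*$-algebras. Corti\~nas--Phillips \cite{CP} and Mahanta \cite{MahO} obtained the same conclusion for $\cO_\infty$-stable $C^*$-algebras. In \cite{Mah} these results are placed in a programme of simplifying homological invariants by tensoring with strongly self-absorbing $C^*$-algebras. The Jiang--Su algebra $\cZ$ is singled out there as the case that matters most for classification, but the comparison theorems do not reach it.

The reason is that tensoring with $\cpt$ or $\cO_\infty$ destroys all bounded traces, whereas tensoring with $\cZ$ preserves them. A trace produces a determinant \cite{HS}, so the two theories differ already in degree one. That degree is well understood, both for $\mathrm{II}_1$ factors \cite{FH,LR} and for regular $C^*$-algebras \cite{Tho,NR2}, and a quotient of algebraic $\K_1$ is part of the invariant that classifies $*$-homomorphisms \cite{CGSTW}. In higher degrees there are Karoubi's regulators \cite{Kar,CK}. However, we know of no $C^*$-algebra with a tracial state whose higher algebraic $\K$-groups have all been described explicitly, and of no $\mathrm{II}_1$ factor whose $\K_2$ is known.

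Following Farah--Szab\'o \cite{FS}, a unital $C^*$-algebra is called {\em $\cZ$-saturated} if each of its separable subalgebras commutes with a unital copy of $\cZ$. Ultrapowers of $\cZ$-stable $C^*$-algebras and of McDuff factors have this property. So does the tensor product of any unital $C^*$-algebra with uncountably many copies of $\cZ$. Our first result needs no hypothesis of nuclearity or simplicity.

\begin{thmquote}[Theorem \ref{Comparison}]
For every $\cZ$-saturated $C^*$-algebra $A$ there is a natural long exact sequence
$$\cdots\map\Ktop_{n+1}(A)\map\HC_{n-1}(A)\map\K_n(A)\map\Ktop_n(A)\map\cdots\map\Ktop_1(A)\map 0,$$
where $\HC$ is algebraic cyclic homology over $\QQ$. In particular, $\K_n(A;\ZZ/m)\cong\Ktop_n(A;\ZZ/m)$ for all $n,m\geqslant 1$.
\end{thmquote}

A sequence of this shape was established by Corti\~nas--Thom \cite{CT} for algebras stabilized by an operator ideal, extending results announced by Wodzicki. There one has infinite matrices at one's disposal, which a unital algebra with a trace does not provide. The cyclic homology term is built from uncompleted tensor products over $\QQ$, and it is enormous for $A=\CC$. For the algebras in the next result we show that only the traces contribute to it.

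\begin{thmquote}[Theorem \ref{Main}]
Let $A$ be a nuclear $\cZ$-saturated $C^*$-algebra, or a norm or tracial ultraproduct of a sequence of unital separable nuclear $\cZ$-stable $C^*$-algebras. For every $n\geqslant 1$ there is a natural exact sequence
$$0\map\K_{2n}(A)\map\K_0(A)\overset{\rho}{\map}A/\overline{[A,A]}\map\K_{2n-1}(A)\map\Ktop_1(A)\map 0,$$
where $\rho$ is the pairing with traces.
\end{thmquote}

For the ultrapower $\cR^\omega$ of the hyperfinite $\mathrm{II}_1$ factor, and for the simple nuclear monotracial $C^*$-algebra $\cZ^{\otimes\omega_1}$, this gives for all $n\geqslant 1$
$$\K_{2n}(\cR^\omega)=0,\quad\K_{2n-1}(\cR^\omega)\cong\RR,\qquad\K_{2n}(\cZ^{\otimes\omega_1})=0,\quad\K_{2n-1}(\cZ^{\otimes\omega_1})\cong\CC^\times.$$
Saturated algebras are nonseparable, but the result says precisely which classes of a separable nuclear algebra survive $\cZ$-stabilization.

\begin{thmquote}[Theorem \ref{Kernel}]
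Let $A$ be any unital nuclear $C^*$-algebra and $n\geqslant 1$. An element of $\K_n(A)$ vanishes in $\K_n(A\otimes\cZ)$ if and only if its topological class vanishes and, for odd $n$, so does its regulator. If $A$ is separable and $\cZ$-stable, then the quotients of the groups $\K_n(A)$ by these kernels fit into the above exact sequence.
\end{thmquote}

For the first theorem we follow \cite{CT} in reducing to the smooth homotopy invariance of infinitesimal $\K$-theory. Dyadic subdivision of a homotopy, as in \cite{CMR,AC}, produces a sequence of classes given by matrices of decreasing norm and increasing size. A trace leaves no room to add them up. The new step is to show that {\em small norm can be exchanged for small rank} (Proposition \ref{Compression}). It rests on the fact that a large Jordan block, translated by a small scalar, is boundedly similar to a rank one perturbation of itself. Classes of small rank can then be added in orthogonal corners, as Fack--de la Harpe did for commutators \cite{FH}.

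For the second theorem we show that every Hochschild homology class of a $C^*$-algebra comes from a unitary representation of a group (Proposition \ref{Unitary}). We then pass to a high tensor power of the representation, where the class vanishes by the law of large numbers. The induction through the K\"unneth formula is modelled on classical proofs of acyclicity of groups \cite{BDH,HM}.

\begin{rem}
We do not decide whether $\K_n(A)\map\K_n(A\otimes\cZ)$ is injective for separable $\cZ$-stable $A$ and $n\geqslant 2$. Thus $\K_n(\cZ)$ itself is determined here only modulo that kernel. Our arguments need copies of $\cZ$ that commute exactly with given elements. We make no assertion about negative degrees.
\end{rem}

\medskip
\noindent
{\bf Notations and conventions:} Apart from ideals and their subalgebras, $C^*$-algebras are unital. They need not be separable. Their tensor product is the minimal one. Ultrafilters are free. We write $U_d=M_{d^\infty}$ for $d\geqslant 2$, and $[A,A]$ for the linear span of the commutators in $A$. A {\em ring} is a $\QQ$-algebra, possibly without unit. An invariant $E$ of unital rings is extended to all rings by $E(S)=\fib(E(S^+)\map E(\QQ))$, where $S^+$ is the unitization. The symbol $\K$ denotes nonconnective algebraic $\K$-theory. The theories $\HH$, $\HC$, $\HN$, $\HP$ are purely algebraic and taken over $\QQ$. A tower of groups is {\em pro-zero} if for every $a$ some transition map into the $a$-th term is zero.

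\section{Saturated $C^*$-algebras and excisive invariants}

\subsection{Saturation}

\begin{defn}
Let $D$ be $\cZ$ or $U_d$. A $C^*$-algebra $A$ is {\em $D$-saturated} if for every countable subset of $A$ there is a unital $*$-homomorphism $D\map A$ whose image commutes with it.
\end{defn}

All filters $\fF$ on a set $I$ are assumed to admit a function $\nu:I\map\{1,2,\dots\}$ that tends to infinity along $\fF$. The {\em reduced product} $\prod_\fF A_i$ is the algebra of bounded families modulo those with $\lim_\fF\|a_i\|=0$. Put $\|a\|_2=\sup_\tau\tau(a^*a)^{1/2}$, where $\tau$ runs through the tracial states and $\sup\emptyset=0$. The families with $\lim_\fF\|a_i\|_2=0$ form the {\em trace-kernel ideal} of $\prod_\fF A_i$. The quotient by this ideal is the {\em tracial reduced product} $\prod^\fF A_i$.

\begin{ex}\label{Examples}
The algebra $A\otimes D^{\otimes\omega_1}$ is $D$-saturated, since a countable subset involves only countably many tensor factors. A reduced product of separable $\cZ$-stable algebras is $\cZ$-saturated, by a diagonal choice of approximately central embeddings of $\cZ$ (see \cite{TW}). Saturation passes to quotients, so the same holds for tracial reduced products. In particular it holds for $\cR^\omega$, which is the tracial ultrapower of $U_2$.
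\end{ex}

The next lemma allows us to work with UHF algebras in place of $\cZ$. A union is {\em $\omega_1$-directed} if any countably many of its terms are contained in a single one.

\begin{lem}\label{Transfer}
Let $G$ be a functor from $C^*$-algebras to spectra that preserves finite products, $\omega_1$-directed unions, and pullbacks along surjections. Suppose that $\pi_nG(A)=0$ for $n\geqslant n_0$ whenever $A$ is $U_d$-saturated for some $d$. Then the same vanishing holds for all $\cZ$-saturated $A$. The statement remains true if all algebras are required to be nuclear.
\end{lem}

\begin{proof}
A class $x\in\pi_nG(A)$ comes from a separable subalgebra $A'$, which may be chosen nuclear if $A$ is. Put $V_d=U_d^{\otimes\omega_1}$ and
$$Y=\{f\in C([0,1],V_2\otimes V_3)\,|\,f(0)\in V_2\otimes 1,\ f(1)\in 1\otimes V_3\}.$$
This is the pullback of $C([0,1],V_2\otimes V_3)$ and $V_2\oplus V_3$ over $(V_2\otimes V_3)^2$. The Mayer--Vietoris sequence gives $\pi_nG(A'\otimes Y)=0$ for $n\geqslant n_0$. Now $Y$ is an $\omega_1$-directed union of copies of the dimension drop algebra $Z_{2^\infty,3^\infty}$, which embeds unitally into $\cZ$ \cite{RW}. Hence $x$ vanishes in $\pi_nG(A'\otimes\cZ)$. By saturation the inclusion $A'\map A$ factors through $A'\otimes\cZ$.
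\end{proof}

\subsection{Infinitesimal $\K$-theory and cyclic homology}
Infinitesimal $\K$-theory is the fibre $\Kinf$ of the Chern character $\K\map\HN$. Until the end of Section \ref{SecHtpy} the letter $F$ stands for either $\Kinf$ or $\HP$. We use the following known properties.
\begin{itemize}
\item $F$ sends every extension of rings to a fibre sequence \cite{Cor,CQ}.
\item $F$ vanishes on nilpotent rings \cite{Goo1,Goo2}.
\item $F$ is a localizing invariant of $\QQ$-linear categories, and $F(S)\simeq F(\pi_0S)$ for connective differential graded $\QQ$-algebras $S$ (\cite{Goo1,Goo2}; see Section 3 of \cite{LT}).
\end{itemize}
Moreover, $F$ preserves $\omega_1$-directed unions. Indeed, $\K$ and $\HH$ preserve all filtered colimits, and $\omega_1$-filtered colimits commute with countable limits.

Call two homomorphisms $\phi_1,\phi_2:S\map S'$ {\em equivalent} if some homomorphism $M_2(S)\map M_2(S')$ restricts to $\phi_i$ between the $i$-th diagonal corners for $i=1,2$. Since $F$ is excisive and matrix stable, it takes the same value on equivalent homomorphisms and is additive on orthogonal sums of homomorphisms. The same applies to $\HH$ on possibly nonunital $C^*$-algebras, because these are $H$-unital \cite{Wod}.

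If $\alpha,\beta:S\map S'$ agree modulo an ideal $\Lambda$, then the splitting $F(S'\times_{S'/\Lambda}S')\simeq F(\Lambda)\oplus F(S')$ yields a difference map $[\beta,\alpha]:F_*(S)\map F_*(\Lambda)$. It is additive on orthogonal sums and invariant under simultaneous conjugation, and $[\beta,\alpha]=[\beta,\gamma]+[\gamma,\alpha]$ if all three maps agree modulo $\Lambda$ (see Chapter 3 of \cite{CMR}).

\begin{lem}\label{Corner}
Let $e$ be an idempotent and $\Lambda$ an ideal in a ring $S$. Then $F(e\Lambda e)\map F(\Lambda\cap SeS)$ is an equivalence.
\end{lem}

\begin{proof}
The quotient of the perfect $S^+$-modules by the thick subcategory generated by $eS^+$ is, after idempotent completion, the category of perfect modules over a connective differential graded algebra with $\pi_0=S^+/SeS$. Hence $F(eSe)\map F(S)\map F(S/SeS)$ is a fibre sequence, and $F(eSe)\simeq F(SeS)$ by excision. Apply this to $S$ and to $S/\Lambda$ and take fibres.
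\end{proof}

\section{Small rank perturbations and the comparison theorem}\label{SecHtpy}

\subsection{Sequences of matrices modulo small rank}
Fix a $U_d$-saturated $C^*$-algebra $A$ and a unital copy $U\subset A$ of $U_d$. Let $B=C^\infty(X,A)$, where $X$ is a simplex. We write $M_\infty(B)=\bigcup_rM_r(B)$ and $r(c,k)=2^k(k+2)^c$.

\begin{defn}
Let $\cO$ be the ring of sequences $b=(b_k)_{k\geqslant 0}$ in $M_\infty(B)$ such that $b_k\in M_{r(c,k)}(B)$ for some $c\in\NN$ and all $k$, and $\sup_k\|\partial^\alpha b_k\|_\infty<\infty$ for every multi-index $\alpha$. Let $\fa$ be the ideal generated by those $q\in\cO$ whose terms are projections in $M_\infty(U)$ with unnormalized trace $O(k^cd^{-2k})$ for some $c$. We set
$$\Lambda=\{b\in\cO\,|\,(2^kb_k)_k\in\cO\},\qquad R=\cO/\fa .$$
\end{defn}

Thus $\Lambda$ is an ideal of sequences of small norm, and $\fa$ is an ideal of sequences of small rank. The projections $1_c=(1_{r(c,k)})_k$ are local units for $\cO$. The ideal $\fa$ contains all finitely supported sequences. We put $N_k=d^{3k}$ and make $\cO$ and $R$ into $\QQ[t]$-algebras by letting $t$ act as the scalar sequence $(1/N_k)_k$.

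Call a $\QQ[t]$-algebra $S$ {\em $t$-radical} if $1+tx$ is invertible in $S^+$ for every $x\in S$. The ring $R$ is $t$-radical, because $1+b_k/N_k$ is invertible for large $k$, with uniform bounds on the derivatives of the inverse. The $t$-radical algebras are closed under limits and filtered colimits. Every $\QQ[t]$-algebra $S$ has a universal map $S\map S^\loc$ to a $t$-radical one, obtained by repeatedly adjoining solutions $y$ of $x+y+txy=x+y+tyx=0$. The functor $(-)^\loc$ preserves filtered colimits and takes unital algebras to unital algebras.

In this subsection and the next, tensor products of $\QQ[t]$-algebras are taken over $\QQ[t]$. For a commutative unital $\QQ[t]$-algebra $C$ and $a\geqslant 1$ put
$$P(C)=(R\otimes C)^\loc,\qquad D_a=\QQ[t,s]/(s^2-t^as).$$
Note that $P(\QQ[t])=R$. For $E=\K$ or $E=\HH$ let $E_a(C)$ be the connective cover of the fibre of the split map $E(P(C)\otimes D_a)\map E(P(C))$ given by $s\mapsto 0$. The homomorphisms $D_{a+1}\map D_a$ with $s\mapsto ts$ make these spectra into a tower.

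\begin{lem}\label{Short}
The evaluations $C[w]\map C$ at $w=0$ and at $w=t$ induce the same map $\pi_*E_a(C[w])\map\pi_*E_a(C)$.
\end{lem}

\begin{proof}
It suffices to treat a class $x\in E_*(P(C[w])\otimes D_a)$. For $c\in\NN$ and a separable subalgebra $A'\subset A$ containing $U$, let $R'\subset R$ be the image of the sequences in $1_c\cO1_c$ whose entries take values in $A'$. The ring $R$ is the directed union of these unital rings. Hence $x$ comes from a class $x'\in E_*(P'\otimes D_a)$, where $P'=(R'\otimes C[w])^\loc$ for some $c$ and $A'$.

Choose a unital copy $V\subset A$ of $U_d$ commuting with $A'$, and unital copies of $M_{N_k}$ in $V$. Let $\cW$ be the algebra of bounded sequences with $k$-th term in $M_{3k+1}\otimes M_{N_k}$. The amplification $(b_k)\mapsto(b_k\otimes 1_{3k+1})$ is an endomorphism of $\cO$ that preserves $\fa$. Multiplying by elements of $\cW$ we therefore obtain a homomorphism $\mu:R'\otimes\cW\map R$.

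Let $f\in\cW$ be a sequence of rank one projections. The $k$-th term of $1_c\otimes f$ has trace $r(c,k)/N_k\leqslant(k+2)^cd^{-2k}$. It is equivalent, over the UHF algebra generated by $U$ and $V$, to a projection over $U$. Thus $1_c\otimes f\in\fa$, and
\begin{equation}\label{rankone}
\mu(R'\otimes Y)=0\quad\text{if every term of $Y\in\cW$ has rank at most one.}
\end{equation}

A projection $q\in\cW$ and an element $Y\in q\cW q$ determine a homomorphism $P'\map P(C)$ by $b\otimes\gamma w^i\mapsto\mu(b\otimes qY^i)\otimes\gamma$. Let $[q,Y]$ be the image of $x'$ under the induced map. This class is additive on orthogonal sums and invariant under similarity in $\cW$. Suppose that $Y$ is triangular with respect to a finite decomposition $q=q_0+\dots+q_{d-1}$. Then the whole image of $P'$ is triangular, since the triangular elements form a $t$-radical algebra. By the additivity theorem $[q,Y]$ does not change when $Y$ is replaced by its diagonal part. If $p=e_{11}\otimes 1\in\cW$, then $[p,0]$ and $[p,t]$ are the two evaluations of $x$. We must show that they agree.

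Write $N=N_k$, and identify $\CC^N$ with the polynomials of degree less than $N$, with orthonormal basis $1,z,\dots,z^{N-1}$. For $0\leqslant j\leqslant 3k$ let $T_jz^i=z^{i+1}$ if $d^j\nmid i+1$, and $T_jz^i=0$ otherwise. Then $T_0=0$, and $T:=T_{3k}$ is a single Jordan block. Decompose $\CC^N$ into $d$ summands according to the coefficient of $d^j$ in the base $d$ expansion of $i$. For this decomposition $T_{j+1}$ is triangular with diagonal part $T_j$. Now put
$$q=1_{3k}\otimes 1,\qquad Y=\diag(T_0,\dots,T_{3k-1}),\qquad Y'=\diag(T_1,\dots,T_{3k}),$$
regarded as sequences in $k$. Then $Y'$ is triangular with diagonal part $Y$ for a decomposition of $q$ into $d$ projections. Hence $[q,Y'+\lambda]=[q,Y+\lambda]$ for $\lambda\in\{0,t\}$. On the other hand $T_0\oplus Y'=Y\oplus T$. Cancelling, we find
$$[p,\lambda]=[p,T+\lambda]\quad\text{for }\lambda\in\{0,t\}.$$

Finally, let $g=\exp(-\frac1N\frac{d}{dz})$, so that $(gh)(z)=h(z-1/N)$. Since $\|\frac{d}{dz}\|\leqslant N$, we have $\|g^{\pm1}\|\leqslant 3$ for all $k$. The operators $g(T+1/N)g^{-1}$ and $T$ both act as multiplication by $z$ on polynomials of degree less than $N-1$. Their difference has rank at most one, so \eqref{rankone} gives $[p,T+t]=[p,T]$.
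\end{proof}

\subsection{Exchanging norm for rank}
We combine Lemma \ref{Short} with a system of simplices of shrinking size. This device is borrowed from the analytic $\K$-theory of Kerz--Saito--Tamme \cite{KST}.

\begin{lem}\label{ProZero}
For $E=\K$ or $\HH$ and every $n\geqslant 0$, the tower $\{\pi_nE_a(\QQ[t])\}_a$ is pro-zero.
\end{lem}

\begin{proof}
For $b\geqslant 0$ consider the simplicial algebra
$$C^b_m=\QQ[t][z_0,\dots,z_m]/(z_0+\dots+z_m-t^b)$$
and put $X^b_a=|E_a(C^b_\bullet)|$.

We first show that $\{\pi_nX_a^b\}_a$ is pro-zero for fixed $b$. Let $P=P(C^b_\bullet)$. Its homotopy groups are modules over $\pi_0C^b_\bullet=\QQ[t]/(t^b)$. The ideal $J_a=sP$ of $P\otimes D_a$ is isomorphic to $P$ as a simplicial vector space, and $J_{a+1}\map J_a$ is multiplication by $t$. Hence $J_{a+b}\map J_a$ is zero on homotopy groups.

In each degree the relative Hochschild complex of $P^+\oplus J_a$ is a sum of tensor products over $\QQ$ with at least one factor $J_a$. The K\"unneth formula and the filtration by Hochschild degree give the assertion for $\HH$.

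For $\K$, note that $G_a=1+M_\infty(J_a)$ is a simplicial group, because $P$ is $t$-radical. As a simplicial set it is $M_\infty(J_a)$, so its homotopy groups are pro-zero. A tower of connected spaces with pro-zero homotopy groups has pro-zero reduced homology, and the converse holds for towers of connected infinite loop spaces. This is the Hurewicz theorem for towers (Chapter III of \cite{BK}, and \cite{Pan}). By the Serre spectral sequence for $\mathrm{GL}(P^+\oplus J_a)=G_a\rtimes\mathrm{GL}(P^+)$, the kernel of
$$H_i(B\mathrm{GL}(P^+\oplus J_a))\map H_i(B\mathrm{GL}(P^+))$$
is pro-zero for every $i$. After the degreewise plus construction, the first space becomes the product of the second with $\Omega^\infty X_a^b$. The latter is connected, since a split radical ideal does not change $\K_0$. Thus $\{\Omega^\infty X^b_a\}_a$ has pro-zero reduced homology, and therefore pro-zero homotopy groups.

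It remains to show that $\pi_nE_a(\QQ[t])\map\pi_nX_a^{n+2}$ is injective. The substitution $z_i\mapsto tz_i$ defines a simplicial homomorphism $C^{b+1}_\bullet\map C^b_\bullet$. In degree $m$ it is the value at $w=t$ of the homomorphism $C^{b+1}_m\map C^b_m[w]$ with $z_i\mapsto wz_i$ for $1\leqslant i\leqslant m$. The value at $w=0$ factors through $\QQ[t]$. Let $\widetilde E_a(C_m^b)$ be the cofibre of the split map $E_a(\QQ[t])\map E_a(C^b_m)$. By Lemma \ref{Short} the map $\widetilde E_a(C_m^{b+1})\map\widetilde E_a(C_m^b)$ is zero on homotopy groups.

Put $\widetilde X^b=|\widetilde E_a(C^b_\bullet)|$. The skeletal filtration of $\pi_{n+1}\widetilde X^b$ has at most $n+2$ steps, and each map $\widetilde X^{b+1}\map\widetilde X^b$ lowers it. Hence $\pi_{n+1}\widetilde X^{n+2}\map\pi_{n+1}\widetilde X^0$ is zero. The boundary map $\pi_{n+1}\widetilde X^{n+2}\map\pi_nE_a(\QQ[t])$ factors through this map, so it vanishes as well.
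\end{proof}

\begin{prop}\label{Compression}
The inclusion induces an isomorphism $F_n(\Lambda\cap\fa)\cong F_n(\Lambda)$ for all $n\geqslant 0$.
\end{prop}

\begin{proof}
The image of $\Lambda$ in $R$ contains $tR$ with nilpotent quotient. By excision it suffices to show that $F_n(tR)=0$ for $n\geqslant 0$. For any theory $G$ write $G^{(a)}$ for the fibre of $G(R\otimes D_a)\map G(R)$. The homomorphism $sR\map tR$ with $sx\mapsto t^ax$ has square zero kernel, and its image is an ideal with nilpotent quotient. Hence the tower $\{F^{(a)}\}_a$ is constant with value $F(tR)$.

By Lemma \ref{ProZero} and Connes' exact sequence, $\{\HC_n^{(a)}\}_a$ is pro-zero for every $n$. So the homotopy limit of $\{\HC^{(a)}\}_a$ vanishes. As $\HP$ is a homotopy limit of shifts of $\HC$, we get $\HP(tR)\simeq\lim_a\HP^{(a)}\simeq 0$. It follows that $\HN^{(a)}_{n+1}\cong\HC^{(a)}_n$. For $n\geqslant 0$ both outer terms of the exact sequence
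$$\HN_{n+1}^{(a)}\map\Kinf_n(tR)\map\K_n^{(a)}$$
are thus pro-zero in $a$, and the middle term vanishes.
\end{proof}

\subsection{Smooth homotopy invariance}

\begin{prop}\label{Invariance}
Let $A$ be $U_d$-saturated or $\cZ$-saturated. Then $F_n(A)\map F_n(C^\infty(\Delta^m,A))$ is an isomorphism for all $m,n\geqslant 0$.
\end{prop}

\begin{proof}
The functor $C^\infty(\Delta^m,-)$ preserves extensions and $\omega_1$-directed unions. By Lemma \ref{Transfer}, applied to the cofibre of the split map $F(A)\map F(C^\infty(\Delta^m,A))$, we may assume that $A$ is $U_d$-saturated. We keep the notation above, with $X=\Delta^m$. Since $X$ is smoothly contractible, it suffices to show that $\ev_0(x)=\ev_1(x)$ for all $x\in F_n(C^\infty([0,1],B))$.

Define homomorphisms $\alpha,\beta,\gamma:C^\infty([0,1],B)\map\cO$ by
$$\alpha(f)_k=\diag\big(f(\tfrac{j}{2^k})\big),\quad\beta(f)_k=\diag\big(f(\tfrac{j+1}{2^k})\big),\quad\gamma(f)_k=\diag\big(f(\tfrac{2j+1}{2^{k+1}})\big),$$
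where $0\leqslant j<2^k$. They agree modulo $\Lambda$. Put $y=[\beta,\alpha](x)\in F_n(\Lambda)$. Its image under $b\mapsto b_0$ is $\ev_1(x)-\ev_0(x)$ in $F_n(M_\infty(B))$, and this group equals $F_n(B)$ by Lemma \ref{Corner}.

The shift $(\sh b)_k=b_{k+1}$ preserves $\cO$, $\Lambda$ and $\fa$. After conjugation by a sequence of permutation matrices, the pair $(\sh\beta,\sh\alpha)$ becomes $(\gamma\oplus\beta,\alpha\oplus\gamma)$. Hence $\sh y=[\gamma,\alpha](x)+[\beta,\gamma](x)=y$. By Proposition \ref{Compression} the class $y$ has a unique lift to $F_n(\Lambda\cap\fa)$, which is again shift invariant.

Choose mutually orthogonal projections $p_k\in U$ of trace $d^{-k-1}$, and $v_k\in U$ with $v_k^*v_k=p_{k+1}$ and $v_kv_k^*\leqslant p_k$. Put $e=(p_k)\in\cO$. Comparison of projections over $U$ shows that $\fa\subset\cO e\cO$ and that $\cO e\cO$ is preserved by the shift. By Lemma \ref{Corner} our lift determines a class $y'\in F_n(e\Lambda e)$ that maps to $y$. It is invariant under the endomorphism $\sh'(b)_k=v_kb_{k+1}v_k^*$ of $e\Lambda e$, because $\sh'$ and $\sh$ are equivalent as homomorphisms into $\Lambda\cap\cO e\cO$.

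The absolutely convergent sum $\sigma(b)=\sum_kb_k$ defines a homomorphism $\sigma:e\Lambda e\map B$. It is the orthogonal sum of $b\mapsto b_0$ and $b\mapsto\sum_{k\geqslant1}b_k$. The partial isometries $v_k$ make the second summand equivalent to $\sigma\sh'$. Therefore
$$\sigma(y')=\ev_1(x)-\ev_0(x)+\sigma(\sh'y')=\ev_1(x)-\ev_0(x)+\sigma(y').\qedhere$$
\end{proof}

\begin{thm}\label{Comparison}
For every $\cZ$-saturated $C^*$-algebra $A$ there is a natural fibre sequence
$$\Sigma\HC(A)\map\tau_{\geqslant1}\K(A)\map\tau_{\geqslant1}\Ktop(A).$$
In particular, $\K_n(A;\ZZ/m)\cong\Ktop_n(A;\ZZ/m)$ for all $n,m\geqslant 1$.
\end{thm}

\begin{proof}
Put $A_\bullet=C^\infty(\Delta^\bullet,A)$. For a functor $G$ from rings to spectra let $G^\rel$ be the fibre of $G(A)\map|G(A_\bullet)|$. It depends exactly on $G$, and it vanishes if every simplicial group $\pi_nG(A_\bullet)$ is constant. Recall that $|\tau_{\geqslant1}\K(A_\bullet)|\simeq\tau_{\geqslant1}\Ktop(A)$ for every Banach algebra \cite{Kar,CK}.

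The fibre of $\tau_{\geqslant1}\K\map\tau_{\geqslant1}\HN$ has homotopy groups $\Kinf_n$ in degrees $n\geqslant1$, a subgroup of $\Kinf_0$ in degree zero, and no others. A simplicial subgroup of a constant simplicial group is constant. Thus Proposition \ref{Invariance} gives $(\tau_{\geqslant1}\K)^\rel\simeq(\tau_{\geqslant1}\HN)^\rel$.

Next consider the fibre sequence $\Sigma\HC\map\tau_{\geqslant1}\HN\map\tau_{\geqslant1}\HP$. Proposition \ref{Invariance} gives $(\tau_{\geqslant1}\HP)^\rel\simeq0$. The unital simplicial ring $A_\bullet$ has $\pi_0=0$, so it is contractible and $|\HC(A_\bullet)|\simeq0$. Hence $(\tau_{\geqslant1}\HN)^\rel\simeq\Sigma\HC(A)$. The last assertion follows because $\HC(A)$ is rational and $\K_0=\Ktop_0$.
\end{proof}

\section{Hochschild homology and the law of large numbers}

\subsection{Hochschild classes come from unitary representations}
For a homomorphism $\pi:\Gamma\map\mathrm U_q(A)$, let $\Gamma$ act on $M_q(A)$ by conjugation. There is a canonical map
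$$\chi_\pi:H_*(\Gamma;M_q(A))\cong\HH_*(\QQ[\Gamma];M_q(A))\map\HH_*(M_q(A))\cong\HH_*(A).$$

\begin{prop}\label{Unitary}
Let $A$ be any $C^*$-algebra. Every element of $\HH_n(A)$ lies in the image of $\chi_\pi$ for some countable group $\Gamma$ and some $\pi:\Gamma\map\mathrm U_q(A)$.
\end{prop}

\begin{proof}
Let $\cA$ be a small model of the category of finitely generated projective Hilbert $A$-modules, and let $\cI\subset\cA$ be the subcategory of isometries. For a functor $\Phi:\cD\map\cA$ from an ordinary category, let $C(\Phi)$ be the Hochschild complex of $\QQ[\cD]$ with coefficients in $\cA(\Phi-,\Phi-)$. Thus
$$C_n(\Phi)=\bigoplus_{x_0\map\cdots\map x_n}\cA(\Phi x_n,\Phi x_0).$$
Let $\mathrm{Im}(\Phi)$ be the image of its homology in $\HH_*(\cA)=\HH_*(A)$. The complex $C(\id_\cA)$ computes Mac Lane homology, which maps isomorphically to Hochschild homology for $\QQ$-algebras (\cite{PW}; Chapter 13 of \cite{Lod}). So $\mathrm{Im}(\id_\cA)=\HH_*(A)$.

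{\em Reduction to isometries.} Let $\cD$ be the category whose objects are strings $\xi=(E_0\map\cdots\map E_n)$ in $\cA$ and whose morphisms are inclusions of faces. Let $\ell:\cD\map\cA$ be the last vertex functor. Barycentric subdivision defines a chain map $C(\id_\cA)\map C(\ell)$. It sends a string $\xi$ with coefficient $m:E_n\map E_0$ to the signed sum of the full flags of faces $\xi_0\subset\cdots\subset\xi_n=\xi$, each with coefficient the composite of $m$ with $E_0\map\ell(\xi_0)$. Under $\ell$ all flags but one become degenerate, and the remaining one gives back $(\xi,m)$. Hence $\mathrm{Im}(\ell)=\HH_*(A)$.

Let $H(\xi)=E_0\oplus\cdots\oplus E_n$ be the orthogonal sum. Let $H'(\xi)$ be the kernel of the canonical split surjection $H(\xi)\map E_n$, with the induced inner product. Inclusions of faces induce isometries on both, so the inclusion $H'\subset H$ is a functor $\Psi:\cD\times[1]\map\cI$. The definition of $\mathrm{Im}$ makes sense for differential graded functors into complexes over $\cA$. By Morita invariance \cite{Kel} it is unchanged when the source is replaced by its pretriangulated hull, or the functor by a quasi-isomorphic one. Now $\ell$ is quasi-isomorphic to the cone of $H'\map H$. This cone factors through the pretriangulated hull of $\QQ[\cD\times[1]]$ via $\xi\mapsto\mathrm{cone}((\xi,0)\map(\xi,1))$. Therefore $\mathrm{Im}(\ell)\subset\mathrm{Im}(\Psi)\subset\mathrm{Im}(\iota)$, where $\iota:\cI\map\cA$ is the inclusion.

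{\em Reduction to endomorphism coefficients.} For a string of isometries $E_0\map\cdots\map E_p$ with composite $v$, consider the subspace $\End(E_0)v^*\subset\cA(E_p,E_0)$. These subspaces form a subcomplex $C'\subset C(\iota)$. It computes the homology $H_*(\cI;\End)$ of the functor $E\mapsto\End(E)$, on which isometries act by $m\mapsto vmv^*$. We claim that $C(\iota)/C'$ is acyclic.

Let $\mathcal G_p$ be the groupoid of such strings and their unitary isomorphisms. It carries the coefficient system $Q=\cA(E_p,E_0)/\End(E_0)v^*$. Form the double complex whose $p$-th column is the bar complex of $\mathcal G_p$ with coefficients in $Q$. Its $q$-th row is the analogue of $C(\iota)/C'$ for the category of strings of $q$ unitaries in $\cI$, which is equivalent to $\cI$. Hence the total complex is quasi-isomorphic to $C(\iota)/C'$. The symmetry that is $-1$ on $E_0$ and $+1$ on its complement is a natural automorphism of the identity of $\mathcal G_p$, and it acts on $Q$ by $-1$. So every column is acyclic, and the claim follows.

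{\em Reduction to groups.} It remains to see that $H_*(\mathrm U_\infty(A);M_\infty(A))\map H_*(\cI;\End)$ is onto. This is an instance of an argument of Djament--Vespa \cite{DV}. For any functor $G$ from $\cI$ to $\QQ$-vector spaces put $G_\infty=\operatorname{colim}_qG(A^q)$. The diagonal functors $\mathrm U_q(A)\map\mathrm U_q(A)\times\cI$ induce a map
$$H_*(\mathrm U_\infty(A);G_\infty)\map H_*(\mathrm U_\infty(A);\QQ)\otimes H_*(\cI;G).$$
Using mapping telescopes, it comes from a natural map of complexes that are exact in $G$. Let $G=\QQ[\cI(E,-)]$, and write $E\oplus E'=A^p$. The group $\mathrm U_\infty(A)$ acts transitively on $\operatorname{colim}_q\cI(E,A^q)$, with stabilizer $\operatorname{colim}_q\mathrm U(E'\oplus A^q)$. By Shapiro's lemma the above map is induced by the inclusion of this stabilizer. That inclusion is a homology isomorphism: at each finite stage, its two composites with the shift $u\mapsto1_p\oplus u$ are conjugate to the standard inclusions. Resolving a general $G$ by sums of such functors shows that the map is always an isomorphism. Now project onto $H_0(\mathrm U_\infty(A);\QQ)\otimes H_*(\cI;\End)$.
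\end{proof}

\subsection{Tracial reduced products}
Let $m_l$ denote a matrix $m\in M_n$ placed in the $l$-th factor of $M_n^{\otimes r}$. The $m_l$ are conjugate under permutations of the factors, and their average is close to a scalar in $2$-norm. We need to pass from $m_1$ to the average with a number of conjugations independent of $r$. In the next lemma $\|\cdot\|_2$ is taken with respect to the normalized trace $\tr$.

\begin{lem}\label{LLN}
For every $r\geqslant 1$ there is $L\geqslant1$ with the following property. For every $n$ there are unitaries $c,u_1,u_2\in M_n^{\otimes r}\otimes M_L$ and a linear map $w:M_n\map M_n^{\otimes r}\otimes M_L$ such that, with $\Pi=\frac12(\Ad u_1+\Ad u_2)$:
\begin{enumerate}
\item for all $v\in\mathrm U(n)$ the unitaries $c,u_1,u_2$ commute with $v^{\otimes r}\otimes1$, and $w\circ\Ad v=\Ad(v^{\otimes r}\otimes1)\circ w$;
\item $\|w(m)\|\leqslant56\|m\|$ and $\|w(m)\|_2\leqslant28\|m\|_2$;
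\item $\|c(m_1\otimes1)c^*-\tr(m)1-(1-\Pi)w(m)\|_2\leqslant(r^{-1/2}+16\cdot2^{-r/2})\|m\|$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $u_1,u_2$ be the canonical generators of the free group $\mathbb F_2$, inside the reduced free product $\CC^r*C^*_{\mathrm{red}}(\mathbb F_2)$ with the uniform state on $\CC^r$. If $x\in\CC^r$ has mean zero, then $\Pi^kx$ is an average of $2^k$ freely independent conjugates of $x$. Voiculescu's inequality $\|\sum x_i\|\leqslant\max\|x_i\|+2(\sum\|x_i\|_2^2)^{1/2}$ for free centred elements \cite{Voi} gives $\|\Pi^kx\|\leqslant3\cdot2^{-k/2}\|x\|$.

By Collins--Male \cite{CM}, norms of polynomials in independent Haar unitary matrices and strongly convergent deterministic matrices converge almost surely to the norms in the reduced free product. Hence for some multiple $L$ of $r$ there are a trace preserving unital embedding $\CC^r\subset M_L$ and unitaries $u_1,u_2\in M_L$ such that $\|\Pi^kx\|\leqslant4\cdot2^{-k/2}\|x\|$ for all $k\leqslant r$ and all $x\in\CC^r$ of mean zero. For $x\in\CC^r$ put $b(x)=\sum_{k<r}\Pi^k(x-\tr x)$. Then
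$$\|b(x)\|\leqslant28\|x\|,\qquad\|x-\tr x-(1-\Pi)b(x)\|\leqslant8\cdot2^{-r/2}\|x\|.$$

Let $e_1,\dots,e_r$ be the minimal projections of $\CC^r$, and let $f_l$ be the flip of the first and $l$-th tensor factors. Regard $u_1,u_2$ as elements of $1\otimes M_L$ and define
$$c=\sum_lf_l\otimes e_l,\qquad w(m)=\sum_lm_l\otimes b(e_l).$$
Then (1) is clear, and $c(m_1\otimes1)c^*=\sum_lm_l\otimes e_l$. For selfadjoint $m$ the $m_l$ can be diagonalized simultaneously, and the two estimates for $b$ apply to each joint eigenvalue. Splitting a general $m$ into real and imaginary parts gives the first bound in (2). It also gives (3), since $\|\frac1r\sum_lm_l-\tr m\|_2\leqslant r^{-1/2}\|m\|$. For the second bound in (2) we may assume $\tr m=0$, as $w(1)=0$. The $m_l$ are then orthogonal, so $\|w(m)\|_2^2=\|m\|_2^2\sum_l\|b(e_l)\|_2^2$. The last sum is the average of $\|b(x)\|_2^2$ over $x\in\{\pm1\}^r$.
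\end{proof}

Order zero maps are understood to be completely positive and contractive. The following form of hyperfiniteness is a variant of the convexity arguments in \cite{HKW,BCW}.

\begin{lem}\label{Hyperfinite}
Let $A$ be separable, nuclear and $\cZ$-stable, let $S\subset A$ be finite, and let $\varepsilon>0$. There are a tensor decomposition $A=A_1\otimes\cZ$, a finite dimensional $C^*$-algebra $G$, and an order zero map $\phi:G\map A_1$ such that $\|1-\phi(1)\|_2<\varepsilon$, and each $a\in S$ satisfies $\|a-\phi(b_a)\otimes1\|_2<\varepsilon$ for some $b_a\in G$ with $\|b_a\|\leqslant\|a\|$.
\end{lem}

\begin{proof}
We may assume that $A$ has a tracial state. For every tracial state $\tau$ the von Neumann algebra $\pi_\tau(A)''$ is hyperfinite \cite{Con}. Order zero maps from finite dimensional algebras into $A^{**}$ are $*$-strong limits of order zero maps into $A$ (Lemma 1.1 of \cite{HKW}). So there are an order zero map $\phi_\tau:G_\tau\map A$ with $G_\tau$ finite dimensional, and elements $b_{a,\tau}$ of norm at most $\|a\|$, such that
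$$h_\tau=|1-\phi_\tau(1)|^2+\sum_{a\in S}|a-\phi_\tau(b_{a,\tau})|^2$$
satisfies $\tau(h_\tau)<\varepsilon^2/8$. By the minimax theorem on the compact convex set of tracial states, some finite convex combination $\sum_j\lambda_jh_{\tau_j}$ has value less than $\varepsilon^2/4$ at every tracial state.

Choose orthogonal positive contractions $e_j\in\cZ$ that approximate, in $2$-norm, orthogonal projections of traces $\lambda_j$ in the weak closure of $\cZ$. If the approximation is close enough, the order zero map $\phi=\bigoplus_j\phi_{\tau_j}\otimes e_j$ into $A_1=A\otimes\cZ$ approximates $1$ and $S\otimes1$ within $\varepsilon/2$. Finally, there is an isomorphism $A\otimes\cZ\otimes\cZ\map A$ that takes $a\otimes1\otimes1$ within $\varepsilon/2$ of $a$ for all $a\in S$ \cite{TW}.
\end{proof}

\begin{prop}\label{Tracial}
Let $M=\prod^\fF A_i$ with all $A_i$ separable, nuclear and $\cZ$-stable. Then $\HH_n(M)=0$ for all $n\geqslant1$.
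\end{prop}

\begin{proof}
We use induction on $n$, for all such algebras at once. Let $z\in\HH_n(M)$. Matrix algebras over $M$ are of the same form, so by Proposition \ref{Unitary} we may assume that $z=\chi_\pi(\zeta)$ with $\Gamma$ countable, $\pi:\Gamma\map\mathrm U(M)$ and $\zeta\in H_n(\Gamma;M)$.

Choose a $\QQ$-linear section $\eta$ of $M\map M/[M,M]$. The map $m\mapsto\diag(m,-\eta[m])$ is equivariant for $\pi$ and $\pi\oplus1$, and its values are sums of commutators. The trivial representation contributes nothing in positive degrees. After replacing $M$ by $M_2(M)$ we may thus assume that $\zeta$ has coefficients in $[M,M]$. By the induction hypothesis and a countable iteration, there is a countable unital subring $S\subset M$ containing $\pi(\Gamma)$ such that
$$\zeta\in H_n(\Gamma;[S,S])\quad\text{and}\quad\HH_p(S)=0\ \text{ for }0<p<n.$$

Apply Lemma \ref{Hyperfinite} to $A_i$, with tolerance $1/\nu(i)$ and with the $i$-th coordinates of bounded lifts of the first $\nu(i)$ elements of $S$. This gives order zero maps $\phi_i$ on algebras $G_i=\bigoplus_jM_{n_{ij}}$. The functionals $\tau(\phi_i(\cdot)\otimes1)$, for tracial states $\tau$ of $A_i$, are traces on $G_i$. Let $\|\cdot\|_2$ be the supremum of the associated seminorms. Let $N$ be the algebra of bounded families in the $G_i$ modulo those that tend to zero along $\fF$ in this seminorm. The $\phi_i$ induce a unital order zero map $N\map M$, hence a $*$-homomorphism. It is injective, since $\phi_i(b)^*\phi_i(b)=\phi_i(1)\phi_i(b^*b)$. Thus $S\subset N\subset M$.

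Lift each $\pi(\gamma)$ to a family of unitaries $v_i(\gamma)\in G_i$. Choose positive integers $r_i$ that tend to infinity so slowly that
$$\lim\nolimits_\fF\,r_i\,\|v_i(\gamma)v_i(\gamma')-v_i(\gamma\gamma')\|_2=0\quad\text{for all }\gamma,\gamma'\in\Gamma.$$
This is possible because $\Gamma$ is countable. Let $L_i$ be given by Lemma \ref{LLN} for $r_i$, and put
$$G_i'=\bigoplus_jM_{n_{ij}}^{\otimes r_i}\otimes M_{L_i}.$$
We embed $G_i$ as the first tensor factor in every summand. Traces on $G_i$ extend uniquely to $G_i'$, and we form $N'\supset N$ from the $G_i'$ as before. Every matrix algebra admits order zero maps to $\cZ$ that are as close to unital in $2$-norm as we wish. Tensoring the summands of $\phi_i$ with such maps into the spare factor $\cZ$ of $A_i$, we extend $N\subset M$ to a $*$-homomorphism $N'\map M$. It is therefore enough to show that $\chi_\pi(\zeta)$ vanishes in $\HH_n(N')$.

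By the choice of $r_i$, the unitaries $1\otimes v_i(\gamma)^{\otimes(r_i-1)}\otimes1$, formed in each summand, define a representation $\sigma:\Gamma\map\mathrm U(N')$ that commutes with $N$. Let $\pi'(\gamma)=\pi(\gamma)\sigma(\gamma)$. The inclusion $\jmath:[S,S]\map N'$ is equivariant for $\pi$ and $\pi'$. We compute $\chi_{\pi'}(\jmath\zeta)$ in two ways.

First, it is the image of $\zeta$ under
$$H_*(\Gamma;[S,S])\overset{\Delta}{\map}H_*(\Gamma;[S,S])\otimes H_*(\Gamma;\QQ)\map\HH_*(S)\otimes\HH_*(\QQ[\Gamma])\map\HH_*(N').$$
Here $\Delta$ is induced by the diagonal of $\Gamma$, the middle map is $\chi_\pi$ on the first factor, and the last map comes from $S\otimes_\QQ\QQ[\Gamma]\map N'$ with $x\otimes\gamma\mapsto x\sigma(\gamma)$. The components of bidegree $(p,n-p)$ with $0<p<n$ vanish because $\HH_p(S)=0$. The component with $p=0$ vanishes because the coefficients lie in $[S,S]$. The remaining component is $\chi_\pi(\zeta)\otimes[1]$. Hence $\chi_{\pi'}(\jmath\zeta)=\chi_\pi(\zeta)$ in $\HH_n(N')$.

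Second, apply Lemma \ref{LLN} in every summand. By (1) and (2) we obtain unitaries $c,u_1,u_2\in N'$ that commute with $\pi'(\Gamma)$, and a well-defined equivariant linear map $w:N\map N'$. The centre-valued traces of the $G_i$ induce a map on $N$ that annihilates $[S,S]$. So (3) gives $\Ad c\circ\jmath=(1-\Pi)\circ w$ on $[S,S]$. Inner automorphisms act trivially on Hochschild homology, so $\chi_{\pi'}\circ\Ad u=\chi_{\pi'}$ for every unitary $u$ commuting with $\pi'(\Gamma)$. Therefore
$$\chi_{\pi'}(\jmath\zeta)=\chi_{\pi'}((1-\Pi)w\zeta)=0.\qedhere$$
\end{proof}

\subsection{Reduced products and nuclear algebras}
The next proof uses the separable stability of trace-kernel ideals, which is familiar from classification theory in the simple case \cite{CGSTW}.

\begin{prop}\label{Reduced}
Let all $A_i$ be separable, nuclear and $\cZ$-stable, and let $J$ be the trace-kernel ideal of $\prod_\fF A_i$. Then $\HH_*(J)=0$, and $\HH_n(\prod_\fF A_i)=0$ for all $n\geqslant1$.
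\end{prop}

\begin{proof}
The second assertion follows from the first by excision and Proposition \ref{Tracial}. For the first, let $C\subset J$ be a separable $C^*$-subalgebra. Lift a strictly positive contraction of $C$ to positive contractions $x_i\in A_i$, and put $\delta_i=\|x_i\|_2^{1/2}+1/\nu(i)$. Let $h_i=f_i(x_i)$, where $f_i$ is $0$ on $[0,\delta_i]$, is $1$ on $[2\delta_i,\infty)$, and is linear in between. Then $h=(h_i)$ acts as a unit on $C$.

The rank of $g_i=(x_i-\delta_i/2)_+$ with respect to any tracial state is at most $2\delta_i$. Over a unital exact $\cZ$-stable algebra, a positive matrix whose rank is less than one for all tracial states is Cuntz subequivalent to $1$ (Proposition 3.2 and Theorem 4.5 of \cite{Ror}, together with \cite{Haa}). Apply this to $g_i\otimes1_{n_i}$ with $n_i=\lfloor1/(4\delta_i)\rfloor$. We obtain rows $v_i$ over $A_i$ with $v_i^*v_i=h_i\otimes1_{n_i}$. Since $n_i\map\infty$, their entries define elements $v^1,v^2,\dots$ of the reduced product with $(v^a)^*v^a=h$ and $(v^a)^*v^b=0$ for $a\neq b$.

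Thus $x\otimes e_{ab}\mapsto v^ax(v^b)^*$ is a $*$-homomorphism $C\otimes\cpt\map J$, and its restriction to the first corner is equivalent to the inclusion of $C$. On Hochschild homology the corner embedding $C\map C\otimes\cpt$ is the product with $[e_{11}]\in\HH_0(\cpt)$. This class is zero \cite{PT}. So $\HH_*(C)\map\HH_*(J)$ vanishes for every $C$.
\end{proof}

\begin{prop}\label{Nuclear}
If $A$ is nuclear and $\cZ$-saturated, then $\HH_n(A)=0$ for all $n\geqslant1$.
\end{prop}

\begin{proof}
By Lemma \ref{Transfer} we may suppose instead that $A$ is nuclear and $U_d$-saturated. The inclusion of a separable nuclear subalgebra $A'$ then factors through $A'\otimes U_d\otimes U_d$. It thus suffices to show that $\HH_n(B)\map\HH_n(B\otimes U_d)$ is zero whenever $B$ is separable, nuclear and $\cZ$-stable.

Let $z\in\HH_n(B)$. By Proposition \ref{Reduced} its image under the diagonal map $B\map\ell^\infty(\NN,B)$ lifts to a class $y\in\HH_n(c_0(\NN,B))$. Let $I\subset\ell^\infty(\NN^2,B)$ be the ideal of double sequences that tend to zero as $\min(k,l)\map\infty$. The pullbacks of $y$ along the two projections $\NN^2\map\NN$ lie in $\HH_n(I)$, and they agree in $\HH_n(\ell^\infty(\NN^2,B))$. The quotient by $I$ is again a reduced product, so its $\HH_{n+1}$ vanishes. Hence the two pullbacks agree already in $\HH_n(I)$.

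The Hochschild homology of an $H$-unital ideal equals that of the ambient unital ring with coefficients in the ideal \cite{Wod,GG}. Represent $y$ by a cycle with coefficients in $c_0(\NN,B)$, and the equality of the pullbacks by a chain with coefficients in $I$. These involve only finitely many coefficients. Choose $k_0<k_1<\cdots$ such that the values of these coefficients at $k_j$, respectively at $(k_j,k_{j+1})$, have norm $O(d^{-2j})$. By restriction we get a cycle $y'$ over $\ell^\infty(\NN,B)$ whose zeroth coordinate represents $z$. It is homologous to its shift $\sh y'$ in the complex with coefficients in the sequences of norm $O(d^{-2j})$. Multiplying all coefficients by the scalar sequence $(d^{j+1})_j$, we obtain $y''\in\HH_n(c_0(\NN,B))$ with zeroth coordinate $d\cdot z$ and with $\sh y''=d\cdot y''$.

Let $p_j\in U_d$ be orthogonal projections of trace $d^{-j-1}$. Define $*$-homomorphisms $\theta,\theta':c_0(\NN,B)\map B\otimes U_d$ by $\theta(b)=\sum b_j\otimes p_j$ and $\theta'(b)=\sum b_j\otimes p_{j+1}$. Then $\theta$ is an orthogonal sum of $d$ homomorphisms equivalent to $\theta'$. Consequently,
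$$\theta(y'')=d\cdot z\otimes[p_0]+\theta'(\sh y'')=z\otimes[1]+\theta(y''),$$
and the image $z\otimes[1]$ of $z$ vanishes.
\end{proof}

\section{Algebraic $\K$-theory and the Elliott invariant}

\subsection{Saturated algebras}
For a $C^*$-algebra $A$ put $\mathrm T(A)=A/\overline{[A,A]}$. This is the space of continuous affine complex valued functions on the tracial states. Let $\rho:\K_0(A)\map\mathrm T(A)$ send the class of a projection to the sum of its diagonal entries.

Recall Karoubi's relative Chern character \cite{Kar,CK}, which is defined for every Banach algebra. It maps $\K_m^\rel(A)=\pi_m\fib(\tau_{\geqslant1}\K(A)\map\tau_{\geqslant1}\Ktop(A))$ to continuous cyclic homology in degree $m-1$. It is obtained by the construction in the proof of Theorem \ref{Comparison}, with the continuous cyclic theories in place of the algebraic ones (Section 4 of \cite{CT}). Composing with powers of the periodicity operator gives natural maps $\K^\rel_{2n-1}(A)\map\mathrm T(A)$.

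The composite $\K_0(A)\cong\Ktop_{2n}(A)\map\K^\rel_{2n-1}(A)\map\mathrm T(A)$ is a component of the topological Chern character. By naturality for homomorphisms $\CC\map M_q(A)$ it is a constant multiple of $\rho$. The constant is the value on the Bott generator of $\Ktop_{2n}(\CC)$, which is nonzero \cite{Kar,CK}. We divide by it, and obtain the natural {\em regulator}
$$\reg:\ker\big(\K_{2n-1}(A)\map\Ktop_1(A)\big)\map\mathrm T(A)/\rho(\K_0(A)).$$
For $n=1$ this is the de la Harpe--Skandalis determinant.

\begin{thm}\label{Main}
Let $A$ be a nuclear $\cZ$-saturated $C^*$-algebra, or a reduced product or tracial reduced product of separable nuclear $\cZ$-stable $C^*$-algebras. For every $n\geqslant1$ the regulator is an isomorphism, and there is a natural exact sequence
$$0\map\K_{2n}(A)\map\K_0(A)\overset{\rho}{\map}\mathrm T(A)\map\K_{2n-1}(A)\map\Ktop_1(A)\map0.$$
\end{thm}

\begin{proof}
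We first check that $[A,A]$ is closed. By Ng--Robert \cite{NR1}, in an exact $\cZ$-stable algebra every $h$ in the closed span of the commutators is a sum of seven commutators $[x,y]$, with $\|x\|\|y\|$ bounded by a universal multiple of $\|h\|$. In the nuclear case we apply this to $A'\otimes\cZ$ for separable nuclear $A'\subset A$. For a reduced product we apply it in each coordinate. The tracial case follows, since the trace-kernel ideal is spanned by commutators by Proposition \ref{Reduced}. Thus $\HH_0(A)=\mathrm T(A)$.

By Propositions \ref{Tracial}, \ref{Reduced} and \ref{Nuclear} the higher Hochschild homology of $A$ vanishes. Connes' exact sequence shows that $\HC_m(A)=0$ for odd $m$, and that the periodicity operator identifies $\HC_{2n-2}(A)$ with $\mathrm T(A)$. The algebra $A$ is $\cZ$-saturated by Example \ref{Examples}. Hence Theorem \ref{Comparison} shows that $\K^\rel_m(A)=0$ for even $m$ and that $\K^\rel_{2n-1}(A)\map\mathrm T(A)$ is an isomorphism. The assertions follow from the long exact sequence and Bott periodicity.
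\end{proof}

\begin{cor}
For every $n\geqslant1$ one has $\K_{2n}(\cR^\omega)=0=\K_{2n}(\cZ^{\otimes\omega_1})$, and the regulator gives isomorphisms $\K_{2n-1}(\cR^\omega)\cong\CC/\RR$ and $\K_{2n-1}(\cZ^{\otimes\omega_1})\cong\CC/\ZZ$.
\end{cor}

\begin{proof}
In both cases $\Ktop_1$ vanishes. The map $\rho$ is the inclusion of $\RR$, respectively of $\ZZ$, into $\CC$.
\end{proof}

\subsection{Jiang--Su stabilization of nuclear $C^*$-algebras}
Let $\overline{\K}_m(A)$ denote the image of the map $\K_m(A)\map\K_m(A\otimes\cZ)$ induced by $a\mapsto a\otimes1$.

\begin{thm}\label{Kernel}
Let $A$ be a nuclear $C^*$-algebra and $n\geqslant1$.
\begin{enumerate}
\item An element of $\K_{2n}(A)$ vanishes in $\K_{2n}(A\otimes\cZ)$ if and only if it vanishes in $\Ktop_{2n}(A)$.
\item An element of $\K_{2n-1}(A)$ vanishes in $\K_{2n-1}(A\otimes\cZ)$ if and only if it vanishes in $\Ktop_{2n-1}(A)$ and its regulator is zero.
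\item If $A$ is separable and $\cZ$-stable, then there is a natural exact sequence
$$0\map\overline{\K}_{2n}(A)\map\K_0(A)\overset{\rho}{\map}\mathrm T(A)\map\overline{\K}_{2n-1}(A)\map\Ktop_1(A)\map0.$$
\end{enumerate}
\end{thm}

\begin{proof}
The algebra $A'=A\otimes\cZ^{\otimes\omega_1}$ is nuclear and $\cZ$-saturated. It is the directed union of the subalgebras $A\otimes\cZ^{\otimes S}$ with $S$ countably infinite, and each of these is isomorphic to $A\otimes\cZ$ by an isomorphism fixing $A$. Hence a class of $A$ vanishes in $A\otimes\cZ$ if and only if it vanishes in $A'$. All the inclusions $A\subset A\otimes\cZ^{\otimes S}\subset A'$ induce isomorphisms on $\Ktop_*$ and on $\mathrm T$. So (1) and (2) follow from Theorem \ref{Main} for $A'$.

For (3) it remains to verify that $\K_{2n}(A)$ maps onto $\ker\rho$, that $\K_{2n-1}(A)$ maps onto $\Ktop_1(A)$, and that the regulator is onto. These three statements hold for $A'$. Every class of $A'$ comes from some $A\otimes\cZ^{\otimes S}$, so they hold for $A\otimes\cZ$. They are invariant under isomorphism, and $A\cong A\otimes\cZ$.
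\end{proof}

\begin{ex}
For $A=\CC$ and $n\geqslant 1$ we find that $\K_{2n}(\CC)\map\K_{2n}(\cZ)$ is zero, and that $\K_{2n-1}(\CC)\map\K_{2n-1}(\cZ)$ has the same kernel as Karoubi's regulator $\K_{2n-1}(\CC)\map\CC/\ZZ$. For the irrational rotation algebra $A_\theta$ the map $\rho$ is injective. Hence $\overline{\K}_{2n}(A_\theta)=0$, and $\overline{\K}_{2n-1}(A_\theta)\cong\ZZ^2\oplus\CC/(\ZZ+\theta\ZZ)$ after a choice of splitting.
\end{ex}

\end{document}
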